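\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}
\newcommand{\Nm}{\mathrm N}\newcommand{\db}{\bar\partial}\newcommand{\bu}{\mathbf u}
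\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hol}{hol}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Ind}{Ind}

\title[The Harris--Venkatesh conjecture for exotic forms]
{The Harris--Venkatesh conjecture for exotic forms: cubic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Harris--Venkatesh conjecture for every tetrahedral newform of weight $1$, and for every octahedral newform whose cubic resolvent field is totally real. The unit that describes the derived Hecke operators is the one whose logarithm is the Petersson norm. The main step shows that cubic base change, realized by the minimal representation of triality $\mathrm{Spin}(8)$, respects integral structures on coherent cohomology. We reduce this to the integrality of a theta $(0,1)$-form, which we prove on the moduli space of abelian threefolds.
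\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f=\sum a_nq^n$ be a cuspidal newform of weight $1$, level $N$ and character $\chi$, and let $f^*=\sum\overline{a_n}q^n$. Realize the Artin representation $\rho$ of $f$ over the ring of integers $\cO$ of a number field in $\C$. Let $\Ad(\rho)$ be the module of matrices of trace $0$, and let $E$ be the field that it cuts out. The $\cO$-module
\[
 \cU:=\Hom_{\cO[\Gal(E/\Q)]}\big(\Ad(\rho),\cO_E^\times\otimes\cO\big)
\]
has rank $1$. For a place $w\nmid N$ of $\overline\Q$ with Frobenius element (or complex conjugation) $\sigma_w$, put $x_w:=2\rho(\sigma_w)-\Tr\rho(\sigma_w)$. Evaluate $\bu\in\cU$ at $x_w$, and then apply $\log|\cdot|$ at $w\mid\infty$ or reduction at $w\mid p$. This defines
\[
 \Reg_\R(\bu)\in\C,\qquad \Reg_{\F_p^\times}(\bu)\in\F_p^\times\otimes\cO[1/6N].
\]

For $p\nmid 6N$, let $X_p$ be the modular curve of level $\Gamma_1(N)\cap\Gamma_0(p)$. Let $\mathfrak S_p$ be the Shimura class of \cite[Section~3.1]{hv}, regarded by Serre duality as a functional on forms of weight $2$ on $X_0(p)$. Set
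\[
 \|f\|^2_{\F_p^\times}:=\mathfrak S_p\big(\Tr_{X_p/X_0(p)}f(z)f^*(pz)\big),
 \qquad
 \|f\|^2_\R:=\int_{X_1(N)}|f|^2\,\frac{dx\,dy}{y}.
\]
These are the norms of \cite{zhang3}, formed with $\Gamma_1(N)$ in place of $\Gamma_0(N)$. The first one records the action on $f$ of the derived Hecke operator at $p$.

\begin{conjecture}[Harris--Venkatesh]\label{conj:hv}
There are $\bu\in\cU$ and an integer $m_f\geq1$ such that
$m_f\|f\|^2_{\F_p^\times}=\Reg_{\F_p^\times}(\bu)$ for all primes $p\nmid 6N$.
\end{conjecture}

Darmon--Harris--Rotger--Venkatesh \cite{dhrv} proved this for dihedral forms under hypotheses on the ramification, and Lecouturier \cite{lecouturier} studied further dihedral cases through triple product $L$-values. Zhang \cite{zhang1} treated all imaginary dihedral forms. He also conjectured that a single unit accounts for both norms, proved this for imaginary dihedral forms \cite{zhang2}, and computed the constants that occur \cite{zhang3}. The local theory of \cite{zhang3} covers many exotic forms. The global arguments in these papers need $f$ to be the theta series of a quadratic field.

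\subsection*{Exotic forms}
If $\Gal(E/\Q)$ is $A_4$ or $S_4$, the \emph{cubic resolvent} $F$ of $f$ is the fixed field of a Sylow $2$-subgroup. In the tetrahedral case $F$ is cyclic, hence totally real.

\begin{theorem}\label{thm:main}
Let $f$ be tetrahedral, or octahedral with totally real cubic resolvent. Then Conjecture~\ref{conj:hv} holds for $f$. More precisely, there are a unique $\bu_f\in\cU\otimes\Q$ and an integer $m_f\geq1$ such that
\begin{enumerate}[(a)]
\item $\|f\|_\R^2=\Reg_\R(\bu_f)$;
\item $m_f\|f\|^2_{\F_p^\times}=\varepsilon\Reg_{\F_p^\times}(m_f\bu_f)$ for every prime $p\nmid 6N$.
\end{enumerate}
Here $\varepsilon=\pm1$ is an absolute constant, which depends only on the sign convention for the Shimura class.
\end{theorem}

Part (a) by itself is a known case of Stark's conjecture, since $\Ad(\rho)$ has a rational character. Its role is to identify the unit in (b). The theorem applies, for example, to the tetrahedral forms of levels $124$ and $133$ and to the octahedral forms of level $229$.

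\begin{remark}
We do not compute $m_f$. The method gives nothing for icosahedral forms or for octahedral forms with complex resolvent, because these do not become dihedral over a totally real field.
\end{remark}

\subsection*{Integral cubic base change}
Over $F$, the form $f$ becomes the theta series of a quadratic extension $L/F$ that is split at one real place. A unit of $L$ then appears as the monodromy of a closed geodesic, as in the real dihedral case of \cite{dhrv}. The difficulty is to return to $\Q$. For this we need base change as a map of complexes that is integral at all levels, and not only as a correspondence between Hecke eigenvalues.

Kazhdan's minimal representation \cite{kazhdan} provides an analytic kernel, which Mao--Rallis \cite{mr} used to study cubic base change. We use a Dolbeault version of it, suggested by the twistor construction of Gross--Wallach \cite{gw}, and regularize it in the manner of Borcherds \cite{borcherds}. The resulting lift sends principal parts on the modular curve to certain $(0,1)$-forms $\Theta_\varphi$ on the Hilbert modular threefold of $F$. These are the theta constants of a family of intermediate Jacobians. The family is not algebraic, but the following still holds.

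\begin{theorem}\label{thm:theta}
Let $F$ be a totally real cubic field, and let $\ell\geq5$ be unramified in $F$. The forms $\Theta_\varphi$ of Equation~\ref{eq:Theta} are integral at $\ell$ in the sense of Definition~\ref{def:int}. In particular, their classes in $H^1(\omega)$ are algebraic and $\ell$-integral.
\end{theorem}

The idea is that $\Theta_\varphi$, multiplied by a holomorphic theta constant, extends to the Siegel space of genus $3$. That space also contains the split cubic algebra. Along its one-dimensional cusps, integrality becomes a statement about classical mock theta functions. A Lefschetz argument then spreads integrality to the whole Siegel variety, and so to every cubic field. This last argument is an integral form of the approach to formal Siegel modular forms taken by Bruinier--Raum \cite{br15,br24}, Flores \cite{flores} and Fan \cite{fan}.

\subsection*{Outline}
Section~\ref{sec:int} defines integral Dolbeault forms and treats indefinite theta series. Section~\ref{sec:theta} proves Theorem~\ref{thm:theta}. Section~\ref{sec:bc} constructs the base change map. Section~\ref{sec:split} computes the Harris--Venkatesh period on one Chebotarev class of primes. Section~\ref{sec:rec} compares the periods at two arbitrary primes, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.

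\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Integral Dolbeault forms}\label{sec:int}

\subsection{Conventions}
Fix a totally real cubic field $F$ and a prime $\ell\geq5$ unramified in $F$. Let $\Lambda\subset\C$ be the integral closure of $\Z_{(\ell)}$. Write $e(x)=\exp(2\pi ix)$ and $\cE(x)=\int_0^xe^{-\pi t^2}dt$. A sign written $\pm$ in an identity is independent of all the data in that identity.

The groups $\SL_2$, $\mathrm{Res}_{F/\Q}\SL_2$ and $\Sp_6$ act on the tube domains $\{Z=X+iY: Y>0\}$ over $J=\Q$, $F$ and $\Sym_3(\Q)$. For $T\in J^\vee$ put $q^T=e(\langle T,Z\rangle)$. A \emph{level} is a neat congruence subgroup $\Gamma$ of level prime to $\ell$, and a \emph{cusp} is a $\Z_{(\ell)}$-point of the group. Let $S_\Gamma$ be the smooth connected open modular variety over $\Lambda$, with Hodge line bundle $\omega$. A function or differential form is \emph{automorphic} if it is smooth, has parallel weight $k\in\frac12\Z$ for some level, and has moderate growth together with its derivatives. A \emph{test function} is a $\Lambda$-valued finite adelic Schwartz function whose component at $\ell$ is the indicator of the standard lattice.

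We use two standard facts \cite{fc,mumford,rapoport}.
\begin{enumerate}
\item[(A1)] The $q$-expansion principle holds for $\omega^k\otimes M$ for every $\Lambda$-module $M$. The non-vanishing loci $D(h)$ of integral cusp forms $h$ are affine and cover $S_\Gamma$.
\item[(A2)] Let $K=\Q$ or $F$, let $r\in K$ be a totally positive $\ell$-unit, and let $\mathfrak n$ be a sufficiently divisible ideal prime to $\ell$. Let $s$ run over the indicators of the cosets of $\mathfrak n$ in its dual lattice for $rx^2$. At a suitable level, the functions
\[
 \theta_s(z,w)=\sum_{x\in K}s(x)\,e\big(\Tr(rx^2z+2rxw)\big)
\]
form a basis of the direct image of $\omega^{1/2}\otimes\cL_r$. Here $\cL_r$ is the line bundle of index $r$ on the universal abelian scheme with periods scaled by $\mathfrak n$. It has no base points. In particular, the $\theta_s(z,0)$ have no common zero on $S_\Gamma$.
\end{enumerate}

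\subsection{Holomorphic parts}
A periodic function or form is \emph{negligible} if it and its derivatives are $O(e^{-Ct})$ for every $C$, as $t\to\infty$ with $Y/t$ in a compact subset of the positive cone. An \emph{error series} is a sum
\[
 \sum_{x\in V}\varphi(x)\,q^{Q(x)}\,\db\cE(\lambda_x(Y))
\]
with the following ingredients. The function $\varphi$ is a test function on a rational vector space $V$, and $Q:V\to J^\vee$ is quadratic. The real function $\lambda_x(Y)$ is linear in $x$, and smooth and homogeneous of degree $\frac12$ in $Y$. The form $2\langle Q(x),Y\rangle+\lambda_x(Y)^2$ is positive definite.

A closed automorphic $(0,1)$-form is \emph{admissible} if at each cusp it is, up to a negligible form, a finite combination of error series with integral modular forms as coefficients.

\begin{lem}\label{lem:hol}
Let $\Psi=\sum c_T(Y)q^T$ be automorphic, with $\db\Psi$ admissible. For each $Y^0>0$ the limits $A_T=\lim_{t\to\infty}c_T(tY^0)$ exist. The series $\hol(\Psi)=\sum A_Tq^T$ has the following properties.
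\begin{enumerate}[(a)]
\item It has no terms with $\langle T,Y^0\rangle<0$, and finitely many with $\langle T,Y^0\rangle\leq C$.
\item Its formation commutes with multiplication by holomorphic modular forms (weakly holomorphic ones if $J=\Q$), and with restriction to rational subtubes containing $iY^0$.
\item Modulo $\Lambda$ it is independent of $Y^0$, and hence supported on $T\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a small convex conical neighbourhood $W$ of $Y^0$, an error series has the primitive
\[
 \Xi=\sum_x\varphi(x)q^{Q(x)}\big(\cE(\lambda_x(Y))-\tfrac12\sgn\lambda_x(Y^0)\big).
\]
Its terms are $O(\exp(-c|x|^2|Y|))$. When $\lambda_x(Y)$ and $\lambda_x(Y^0)$ have the same sign, this is the Gaussian tail bound. Otherwise $x$ is near the hyperplane $\lambda_x(Y^0)=0$, where $\langle Q(x),Y\rangle$ is itself positive definite. By dominated convergence the coefficients of $\Xi$ tend to $0$ along the ray, and they still do after the operations in (b). Moving $Y^0$ slightly changes $\Xi$ by a holomorphic series with coefficients in $\Lambda$.

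Subtract the corresponding combination of such primitives from $\Psi$. The result $\Psi'=\sum c'_Tq^T$ has moderate growth, and $\db\Psi'$ is negligible. So each $c'_T$ tends to a limit $A_T$ with negligible error, and the limit is the same along all rays in $W$. Moderate growth forces $A_T=0$ unless $T\geq0$ on $W$.

Given $T$, integrate $dc'_T$ along a segment in $W$ of length $\asymp t$ that starts at $tY^0$ and on which $\langle T,Y\rangle$ decreases by $c|T|t$. This bounds the $T$-th term of $\Psi'$ at $tY^0$ by $t^{O(1)}e^{-c|T|t}$, plus a negligible quantity that is summable in $T$. Hence $\sum A_Tq^T$ is an asymptotic expansion of $\Psi'$ along the ray, to any exponential precision. The three assertions follow.
\end{proof}

\begin{defn}\label{def:int}
A function $\Psi$ as in Lemma~\ref{lem:hol} is \emph{good} if $\hol(\Psi|\gamma)$ has coefficients in $\Lambda$ for every cusp $\gamma$. It is \emph{integral} if, for each integral cusp form $h$, some $h^n\Psi$ is good. An admissible form $\alpha$ is \emph{integral} if, for each such $h$, some $h^n\alpha$ has a good primitive.
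\end{defn}

Suppose that $\alpha$ is integral of level $\Gamma$. Two good primitives differ by an integral modular form, and level covers of the affine scheme $D(h)$ are \'etale torsors. So after increasing $n$ we can choose the primitive to have level $\Gamma$. Dividing it by $h^n$ gives a \emph{local primitive} of $\alpha$ on $D(h)$. The differences of the local primitives form a \v Cech cocycle, and so define
\[
 \cl(\alpha)\in H^1(S_\Gamma,\omega^k).
\]
We fix its sign so that its image over $\C$ is the Dolbeault class of $\alpha$. By (A1), if $\db\Psi$ is integral and $\hol(\Psi)$ has coefficients in $\Lambda$ at one cusp, then $\Psi$ is integral.

\begin{lem}\label{lem:div}
Let $(s_{ij})$ be a matrix of integral modular forms that is injective at every point of $S_\Gamma$. If the $\alpha_j$ are admissible and all the sums $\sum_js_{ij}\alpha_j$ are integral, then each $\alpha_j$ is integral.
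\end{lem}

\begin{proof}
The matrix has a left inverse over the affine scheme $D(h)$. Its entries are integral modular forms divided by a power of $h$.
\end{proof}

\begin{lem}\label{lem:cup}
Let $S_1\to S_0$ be a level cover with group $\Delta$, and let $x:\Delta\to\Z$ lift a homomorphism to $\Z/\ell^r$. Suppose that
\[
 \db\Psi=\alpha+\ell^r\alpha',\qquad
 \Psi|\delta-\Psi=x(\delta)\Phi+\ell^r\Psi_\delta\quad(\delta\in\Delta),
\]
where $\Psi,\Psi_\delta,\alpha'$ are integral on $S_1$, where $\alpha,\Phi$ are integral on $S_0$, and where $\Phi$ is holomorphic. Then $x\cup\Phi=\pm\cl(\alpha)$ in $H^1(S_0,\omega^k/\ell^r)$.
\end{lem}

\begin{proof}
Take local primitives $\Psi_i$ and $\Psi_i'$ of $\alpha$ and $\alpha'$ over a cover $D(h_i)$ of $S_0$. Then $s_i=\Psi-\Psi_i-\ell^r\Psi'_i$ is a holomorphic integral section. Modulo $\ell^r$ we have $s_i|\delta-s_i=x(\delta)\Phi$, so $s_i-s_j$ represents $\pm x\cup\Phi$. Finally, $s_i-s_j\equiv\Psi_j-\Psi_i$.
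\end{proof}

\subsection{Indefinite theta series}
Let $(V,Q)$ be a quadratic space over $K=\Q$ or $F$ with a self-dual lattice at $\ell$. Assume that it has signature $(n-1,1)$ at the first real place and is positive definite at the others. For a negative vector $c$ at the first place, put $\lambda^c_x=(x,c)\sqrt{-y_1/Q(c)}$, where $(x,x)=2Q(x)$. For $c,c'$ in the same negative cone, set
\[
 \vartheta_{\varphi,c}=\sum_x\varphi(x)q^{Q(x)}\db\cE(\lambda_x^c),\qquad
 Z_{\varphi,c,c'}=\sum_x\varphi(x)q^{Q(x)}\big(\cE(\lambda_x^c)-\cE(\lambda_x^{c'})\big).
\]
These are automorphic of weight $n/2$, and $\SL_2(K)$ acts on them through the Weil representation on $\varphi$ \cite{km,vigneras,zwegers}. The function $Z_{\varphi,c,c'}$ is a primitive of $\vartheta_{\varphi,c}-\vartheta_{\varphi,c'}$. It is good, since its holomorphic part is obtained by replacing $\cE$ with $\frac12\sgn$.

\begin{prop}\label{prop:unary}
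Every $\vartheta_{\varphi,c}$ is integral.
\end{prop}

\begin{proof}
The assertion does not depend on $c$. Choose $c\in V$ integral at $\ell$ with $Q(c)$ an $\ell$-unit, and split off the holomorphic theta series of $c^\perp$. This reduces us to $V=\langle\delta\rangle$.

Choose $\ell$-units $\delta_0$ and $r$ such that $\delta_0$ has the signs of $\delta$, and such that $r$, $r+\delta_0$, $2r+\delta_0$ are totally positive $\ell$-units. Scaling both, we may assume that $\delta_0r(r+\delta_0)\in\delta K^{\times2}$. In $\langle\delta_0,r,r\rangle$ take
\[
 v=(1,1,1),\qquad c=(r,-\delta_0,0),\qquad c'=(r,0,-\delta_0).
\]
Then $c$ and $c'$ lie in one negative cone of $v^\perp$, and $Kc\cong\langle\delta\rangle$.

Fix a test function $\varphi_0$ on $\langle\delta_0\rangle$. Let $s$ run over the basis of (A2) for $\langle r\rangle$, with $\mathfrak n$ sufficiently divisible. Let $\alpha_s(w)$ be the series $\vartheta_{\varphi_0\otimes s,c}$ with the factor $e(\Tr((x,v)w))$ inserted. Then
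\[
 \alpha_s(w)=\sum_j\vartheta_{\varphi_{s,j},c}\,\theta_j(w),
\]
where the $\varphi_{s,j}$ are test functions on $Kc$ and the $\theta_j$ are the basis for $\cL_{r+\delta_0}$. Expand $\alpha_s\theta_{s'}-\alpha_{s'}\theta_s$ in the basis for $\cL_{2r+\delta_0}$. Each coefficient has the form $\vartheta_{\varphi,c}-\vartheta_{\varphi,c'}$ on $v^\perp$, and so is integral.

On each fibre of the abelian scheme, the kernel of $(t_s)\mapsto(t_s\theta_{s'}-t_{s'}\theta_s)$ is $H^0(\cL_{\delta_0})$, since the $\theta_s$ have no common zero. This space vanishes in every characteristic, because effective divisors on an abelian variety are nef and $\delta_0$ is negative at one place. By Lemma~\ref{lem:div}, every $\vartheta_{\varphi_{s,j},c}$ is integral.

Finally, let $\varphi$ be any test function on $Kc$. Its tensor product with the indicator of a lattice in $K(1,1,0)$ is a $\Lambda$-combination of functions $\varphi_0\otimes s$. Hence $\varphi$ is a $\Lambda$-combination of functions $\varphi_{s,j}$.
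\end{proof}

\section{Integrality of the cubic theta form}\label{sec:theta}

\subsection{Definition}
Let $J=F$ or $\Sym_3(\Q)$, with norm or determinant $\Nm$ and adjugate $B^\#=\Nm(B)B^{-1}$. Let $m\in\Q$ be a positive $\ell$-unit. For $(a,B)\in\Q\oplus J$ put
\begin{align*}
 \cQ_Z(a,B)&=\Tr(B^\#Z)+a\Tr(BZ^\#)+a^2\Nm(Z),\\
 \lambda_{a,B}(Z)&=\sqrt{m\Nm(Y)}\,\big(\Tr((B+aX)Y^{-1})+ia\big).
\end{align*}
For a test function $\varphi$, define the closed $(0,1)$-form
\begin{equation}\label{eq:Theta}
 \Theta_\varphi=\sum_{a,B}\varphi(a,B)\,e(-m\cQ_Z(a,B))\,\db\cE(\lambda_{a,B}(Z)).
\end{equation}
Apart from the factor $\varphi\,\db\lambda$, the summand has absolute value
\begin{equation}\label{eq:gauss}
 \exp\Big(-\pi m\Nm(Y)\big(a^2+\Tr\big(((B+aX)Y^{-1})^2\big)\big)\Big).
\end{equation}

To see that $\Theta_\varphi$ is automorphic, consider the symplectic module $\W=\Q\oplus J\oplus J^\vee\oplus\Q$. It is the twisted tensor cube for $\SL_2(F)$, and the primitive part of $\wedge^3$ for $\Sp_6$. Use the Schr\"odinger model of its Weil representation for the character $e(mx)$, on functions of $(a,B)$. Translation by $X$ sends $\phi$ to $e(-m\cQ_X)\phi(a,B+aX)$, and the Siegel Levi acts linearly. A generator of the Hodge line in $\W_\C$ at $Z$ acts by
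\begin{equation}\label{eq:D}
 D_Z=\partial_a-Z\cdot\partial_B-2\pi im\big(\Tr(BZ^\#)+a\Nm(Z)\big).
\end{equation}
The summand of Equation~\ref{eq:Theta} is equivariant for the Siegel parabolic, with weight $k=(3+\dim J)/6$. At $Z=i$ it is the vacuum $\phi^0=\exp(-\pi m(a^2+\Tr B^2))$ multiplied by
\[
 \db\lambda=\tfrac{i\sqrt m}{4}\Tr\big((\Tr B-ia-2B)\,d\bar Z\big).
\]
This product is a constant multiple of $(\db D_{\bar Z})\phi^0$, and $D_{-i}\phi^0=0$. It is therefore also equivariant for the maximal compact subgroup. The Hodge line contributes $1$ to the weight and the vacuum contributes $k-1$.

Thus $\Theta_\varphi$ is automorphic of weight $1$ or $\frac32$, and its translate to any cusp is another $\Theta_{\varphi'}$. The terms with $a=0$ form an error series, and the others are negligible. So $\Theta_\varphi$ is admissible.

\subsection{Formal Siegel modular forms}
Embed $\cH\times\cH_2$ block-diagonally in the Siegel space, with coordinates $(\tau,Z_2)$. Let $\SL_2\subset\Sp_6$ act on $\tau$.

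\begin{lem}\label{lem:formal}
Let $\Gamma\subset\Sp_6(\Z)$ be a principal level divisible by $8$, let $k\in\Z$, and let $M$ be a $\Lambda$-module. Suppose that for each cusp $\gamma$ we are given $A_\gamma=\sum_{T\geq0}A_{\gamma,T}q^T$ with coefficients in $M$, depending only on $\Gamma\gamma$, such that:
\begin{enumerate}[(i)]
\item $A_{\gamma g}=A_\gamma|g$ for $g$ in the Siegel parabolic over $\Z_{(\ell)}$;
\item for all $\gamma$ and $T_2$, the coefficients of $q^{T_2}$ in $A_{\gamma\delta}|_{\cH\times\cH_2}$, for $\delta\in\SL_2(\Z_{(\ell)})$, are the expansions of a section of $\omega^k\otimes M$ on an open modular curve.
\end{enumerate}
Then the $A_\gamma$ are the expansions of a section of $\omega^k\otimes M$ on $S_\Gamma$.
\end{lem}

\begin{proof}
Let $\pi:\bar S\to S^*$ be the map from a smooth projective toroidal compactification to the minimal one, over a cyclotomic Dedekind subring $R\subset\Lambda$. Let $U^*\subset S^*$ be the union of the strata of genus $\geq2$. Put $U=\pi^{-1}(U^*)$, and let $\mathcal I$ be the ideal of $\bar S-U$.

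\emph{Jacobi forms.} Jacobi forms in $\tau$ of matrix index $T_2$ are the sections of a vector bundle on an open modular curve. By (i), the Fourier--Jacobi coefficient of $A_\gamma$ of index $T_2$ is a section of this bundle, tensored with $M$, over the Tate curve. On a finite \'etale cover, evaluation at enough torsion points of order prime to $\ell$ embeds the bundle as a direct summand of a sum of copies of $\omega^k$. By (i) and (ii), the values at these points are global sections. Applying a retraction and descending, we see that the coefficient is a Jacobi form with values in $M$.

\emph{A formal section.} The completions of $\bar S$ along the preimages of the strata of genus $1$ and $0$ are described by Fourier--Jacobi and Fourier expansions \cite[Chapters~IV and~V]{fc}. So we have a section on each of these completions. They agree on the punctured formal neighbourhoods of the genus $0$ fibres, since agreement can be checked on $q$-expansions. Formal gluing gives an element of
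\[
 \varprojlim_n H^0\big(\bar S,(\omega^k/\mathcal I^n\omega^k)\otimes M\big).
\]

\emph{Cohomological dimension.} Suppose that a separated Noetherian scheme has an affine open subset with closed complement $Z$. The local cohomology sheaves along $Z$ vanish in degrees $\geq2$. Hence the coherent cohomological dimension of the scheme is at most $\mathrm{cd}\,Z+1$ (cf.\ \cite{rv}). Now divide $U^*$ into five successive layers:
\begin{enumerate}[(1)]
\item non-hyperelliptic Jacobians of genus $3$;
\item hyperelliptic Jacobians of genus $3$;
\item products of an elliptic curve and a Jacobian of genus $2$;
\item products of three elliptic curves, and boundary Jacobians of genus $2$;
\item boundary products of two elliptic curves.
\end{enumerate}
Since $\ell$ is odd, these are the loci where the number of vanishing even theta constants is respectively $0$, $1$, $6$, either $9$ or $16$, and $18$. A locus where a prescribed set of theta constants vanishes and the rest do not is affine over $R$. Each layer is a disjoint union of such loci, closed in that layer. Thus $\mathrm{cd}\,U^*\leq4$, and the genus $2$ boundary has $\mathrm{cd}\leq1$. Over that boundary $\pi$ has fibres of dimension $2$, so the Leray spectral sequence gives $\mathrm{cd}\,U\leq4$.

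\emph{Algebraization.} The finite $R$-modules $X_n^i=\mathrm{Ext}^i(\mathcal I^n\omega^k,\Omega^6_{\bar S})$ have direct limit $H^i(U,\Omega^6\otimes\omega^{-k})$. This vanishes for $i\geq5$. By Serre duality, the groups $H^j(\bar S,\mathcal I^n\omega^k\otimes M)$ for $j\leq1$ are built from $\Hom_R(X_n^i,M)$ and $\mathrm{Ext}_R^1(X_n^i,M)$ with $i\geq5$. These inverse systems are therefore pro-zero, and the formal section comes from $\bar S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:theta}}
First take $J=\Sym_3(\Q)$. By Lemma~\ref{lem:div}, it is enough to consider integral cusp forms $h$ for which $h\Theta_\varphi$ has large integer weight $k$. This form is closed and square integrable. The $L^2$ estimate for a positive line bundle on a complete K\"ahler manifold gives $h\Theta_\varphi=\db\Psi$ with $\Psi$ square integrable. Interior elliptic estimates show that $\Psi$ is automorphic.

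Let $A_\gamma$ be $\hol(\Psi|\gamma)$ modulo $\Lambda$. By Lemma~\ref{lem:hol}, these series are supported on $T\geq0$ and satisfy condition (i) of Lemma~\ref{lem:formal} with $M=\C/\Lambda$. We check (ii), where we may take $\gamma=1$.

Restrict $\Psi$ to $\cH\times\cH_2$. Let $\psi(\tau,t)$ be the coefficient of $q^{T_2}$ at $Y_2=t\cdot1$, and put $y=\mathrm{Im}\,\tau$. Write $B=\begin{pmatrix}b&\beta\\{}^t\beta&B_2\end{pmatrix}$. By Equation~\ref{eq:gauss}, the terms of $\Theta_\varphi$ with $(a,b)\neq(0,0)$ are $O(e^{-ct^2/y})$ in total for $t\geq y\gg1$.

In the terms with $a=b=0$, we have $\lambda=\sqrt{my}\Tr B_2$, which does not depend on $t$. The exponent of $q$ is $-m\det B_2$ in the variable $\tau$, and it is a positive semidefinite expression in $\beta$ alone in the variable $Z_2$. Only finitely many $\beta$ contribute to a given $T_2$.

It follows that $\psi(\tau,t)$ converges as $t\to\infty$ to a smooth modular function $\psi(\tau)$ of weight $k$. Moreover, $\db\psi$ is a combination of forms $\vartheta_{\varphi',c}$ for the space $(\Sym_2(\Q),-m\det)$, with integral modular forms as coefficients. By Proposition~\ref{prop:unary}, we can write
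\[
 \psi=\Delta^{-j}\Psi'+g,
\]
where $\Delta$ is the discriminant, $\Psi'$ is good, and $g$ is modular and holomorphic on $\cH$.

Let $c_n(y,t)$ be the coefficient of $e(n\tau)$ in $\psi(\tau,t)$. The estimate above gives
\[
 \partial_tc_n=O\big(\exp(2\pi ny+2\pi t\Tr T_2-ct^2/y)\big).
\]
So for $C$ large, $c_n(y,Cy)$ and $c_n(y,\infty)$ have the same limit as $y\to\infty$. One $C$ works for all $n\leq0$. By Lemma~\ref{lem:hol}, this limit vanishes for $n\ll0$, and modulo $\Lambda$ it is the $(n,T_2)$-coefficient of the restriction of $A_1$. The same holds at every cusp $\delta$. Thus $g$ is weakly holomorphic, and its reduction modulo $\Lambda$ is the section required in (ii).

Lemma~\ref{lem:formal} now gives a section of $\omega^k\otimes\C/\Lambda$. Over the affine scheme $D(h)$ it lifts to $g'/h^n$, with $g'$ a complex modular form. Then $h^n\Psi-g'$ is a good primitive of $h^{n+1}\Theta_\varphi$. This settles the Siegel case.

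Now choose a $\Z$-basis $(\omega_i)$ of $\cO_F$, and embed $F$ in $\Sym_3(\Q)$ by $b\mapsto(\Tr b\omega_i\omega_j)$. The determinant restricts to an $\ell$-unit multiple of the norm. The embedding induces a morphism of the modular varieties over $\Lambda$. In real coordinates that make $F$ diagonal, we have $\Sym_3=F\oplus F^\perp$, where $F^\perp$ consists of the off-diagonal matrices. This splitting is defined over $\Z_{(\ell)}$.

For diagonal $Z=z$ and $B=b+v$, the function $\lambda_{a,B}$ does not depend on $v$, and
\[
 \cQ_z(a,b+v)=\cQ_z(a,b)-(v_{23}^2z_1+v_{13}^2z_2+v_{12}^2z_3).
\]
The last term is given by a totally positive quadratic form of rank $1$ over $F$, unimodular at $\ell$. Hence the Siegel form $\Theta_{\varphi\otimes s}$ restricts to $\Theta_\varphi\cdot\theta_s(z,0)$.

By Lemma~\ref{lem:hol}(b), good primitives restrict to good primitives. So $h^n\theta_s\Theta_\varphi$ is integral on the Hilbert variety, for all $s$, all integral Siegel cusp forms $h$, and $n$ large. The forms $h^n\theta_s$ have no common zero there. Lemma~\ref{lem:div} finishes the proof. \qed

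\section{Cubic base change}\label{sec:bc}

\subsection{The minimal representation}
Let $\mathsf G$ be the simply connected quasi-split group of type $D_4$ attached to $F$. Its Lie algebra is
\[
 \mathfrak{sl}_2\oplus\mathfrak{sl}_2(F)\oplus(\Q^2\otimes\W).
\]
Let $\mathsf N\subset\SL_2$ and $\mathsf N_F\subset\SL_2(F)$ be the upper unipotent subgroups. Let $e_1,e_2$ be the basis of $\Q^2$, and let $w_0\in\W$ be a highest vector. We use two Heisenberg subgroups. The first, $\mathsf H$, is generated by $e_1\otimes\W$ and has centre $\mathsf N$. The second, $\mathsf H'$, has centre $e_1\otimes w_0$.

A character of $\mathsf H'$ is a quadruple $\xi=(m,\beta,\nu,d)$ in $\Q\oplus F\oplus F\oplus\Q$. Here $m$, $\nu$ and $d$ are its components on $\mathsf N$, $\mathsf N_F$ and $e_2\otimes w_0$. The minimal orbit $\Omega$ is the closure, with $0$ removed, of the set of points
\[
 \xi(m,b)=m(1,b,-b^\#,-\Nm b).
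\]
Let $\chi_F$ be the discriminant character of $F$, and write $\zeta_F(s)/\zeta(s)=\sum c(n)n^{-s}$.

The group $\mathsf G$ has an automorphic minimal representation $\Pi=\otimes\Pi_q$. We use the following properties from \cite{kazhdan,ggj,gs,mr}, written in our coordinates.
\begin{enumerate}
\item[(M1)] For finite $q$, the nontrivial characters of $\mathsf H'$ that occur in $\Pi_q$ are those in $\Omega(\Q_q)$, each once. The corresponding functionals $c_v(\xi)$ are locally constant in $\xi$. The Levi factor permutes them up to roots of unity and powers of $\sqrt q$. The global Fourier coefficient at $\xi\in\Omega(\Q)$ is the product of the local functionals.
\item[(M2)] For $m\neq0$, the $m$-th twisted Jacquet module along $\mathsf N$ is the Weil representation of $\SL_2(F_q)\ltimes\mathsf H$. The image $\varphi_{v,m}$ of $v$ satisfies $\varphi_{v,m}(0,b)=c_v(\xi(m,b))$. The $m$-th global Fourier coefficient is the theta series $\sum_{a,b}\varphi_{v,m}(a,b)$. The element $\diag(t,t^{-1})\in\SL_2$ changes $\varphi_{v,m}(a,b)$ into $\chi_F(t)|t|\,\varphi_{v,t^2m}(a/t,b/t)$.
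\item[(M3)] For $q\nmid 6\,\mathrm{disc}F$, the spherical vector has $c_v(\xi)=c(q^n)$ if $\xi$ is integral and exactly divisible by $q^n$, and $c_v(\xi)=0$ if $\xi$ is not integral. This is the Whittaker function of the representation of $\GL_2$ attached to $\zeta_F/\zeta$, from which $\Pi_q$ is obtained by parabolic induction.
\item[(M4)] At the real place, the spherical vector $v_\infty$ is given by \cite{kpw}
\[
 \phi_m(a,b)=\frac1{\sqrt{1+a^2}}\,
 K_0\bigg(2\pi|m|\frac{\sqrt{\prod_j(1+a^2+b_j^2)}}{1+a^2}\bigg)\,
 e\Big(\frac{ma\Nm b}{1+a^2}\Big).
\]
\end{enumerate}
For $g\in\SL_2(\Q_q)$ and $\nu\in F_q$, put
\[
 w_v(g,\nu)=c_{gv}(-\Nm\nu,-\nu^\#,\nu,1).
\]
Under left translation by $\mathsf N$, this function transforms by the character of index $-\Nm\nu$.

\begin{lem}\label{lem:local}
Let $q\neq\ell$ be finite. The map $v\mapsto w_v$ is injective. Its image contains all locally constant functions with the above equivariance and with compact support modulo $\mathsf N$. If $w_v$ takes values in $\Lambda$, then $c_{gv}(\xi)\in\Lambda$ for all $g\in\mathsf G(\Q_q)$ and all $\xi$.
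\end{lem}

\begin{proof}
Let $\mathsf Z$ be the subgroup with Lie algebra $\Q^2\otimes w_0$. Regard $\Pi_q$ as a sheaf on the dual of the abelian group $\mathsf Z\mathsf N_F$. By (M1), its stalks at the characters nontrivial on $\mathsf Z$ are lines, and the $w_v(g,\nu)$ are coordinates on them. This gives the assertion on the image. It also gives injectivity, since no nonzero vector is fixed by $\mathsf Z$.

The parabolic subgroup normalizing $\mathsf Z$ permutes these coordinates up to units of $\Lambda$. The derived group of the Levi factor of $\mathsf H'$ acts by Weil representations, by the conjugate of (M2). The coordinates at characters nontrivial on $e_1\otimes w_0$ are, up to units, the point evaluations of the Schr\"odinger models. Weil operators preserve $\Lambda$-valued functions, and these characters are dense. So both groups preserve the integrality of $w_v$. They generate $\mathsf G(\Q_q)$.
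\end{proof}

\subsection{The Dolbeault kernel}
Fix a finite vector $v=\otimes v_q$ that is spherical at $\ell$ and has every $w_{v_q}$, $q\neq\ell$, valued in $\Lambda$. Assume that some $w_{v_q}$ is compactly supported away from $\nu=0$. Then the automorphic forms below have no constant term along $\mathsf N_F$.

Put $Z_0=(-i,-i,-i)$, and let $Z_j$ be obtained from it by changing the $j$-th sign. Let $\kappa_j$ be the image of $v_\infty$ under the element of $e_1\otimes\W_\C$ that acts by
\[
 \frac{D_{Z_0}}{4\pi i}\quad(j=0),\qquad -\frac{D_{Z_j}}{4\pi i}\quad(j=1,2,3).
\]
Since $v_\infty$ is spherical, we may replace this element by its noncompact component. We find that $\kappa_j$ has weight $-1$ for the $j$-th factor of $\SL_2(\R)^4$ and weight $1$ for the others. Write the automorphic forms attached to $\kappa_j\otimes v$ in classical normalization, multiply them by $\db\log y_j$, and sum over $j$. The result is an automorphic $(0,1)$-form $\cK_v(z_0,z)$ of weight $1$ on $\cH\times\cH^3$.

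On the punctured $(A,B)$-plane, put $r=\sqrt{A^2+B^2}$, $K=K_0(2\pi r)$, and
\[
 \eta=\frac{e^{2\pi A}}{2\pi}\big((2\pi K-K_A)\,dB+K_B\,dA\big).
\]
Bessel's equation shows that $\eta$ is closed, and its period around $0$ is $1$. Off the positive $A$-axis it has a primitive that tends to $0$ as $r-A\to\infty$. Let $\eta_{m,b}$ be its pullback under
\begin{equation}\label{eq:AB}
 A=m\big(y_0-\Tr(b^\#y)\big),\qquad
 B=m\sqrt{y_0\Nm y}\,\big(\Tr(b/y)-\Nm b/y_0\big).
\end{equation}

\begin{lem}\label{lem:kernel}
\begin{enumerate}[(a)]
\item For $\nu\neq0$, the $\nu$-th Fourier term of $\cK_v$ is
\[
 \sum_{\gamma\in\mathsf B(\Q)\backslash\SL_2(\Q)}\ \sum_{-mb^\#=\nu}
 c_{\gamma v}(\xi(m,b))\,\big(e(mz_0)q^\nu\eta_{m,b}^{0,1}\big)\big|\gamma,
\]
where $\mathsf B$ is the Borel subgroup. In particular, $\cK_v$ is closed.
\item For $m>0$, the coefficient of $e(mz_0)$ in $\cK_v$ is $\Theta_{\varphi_{v,m}}$ plus the theta series of a remainder. For $y_0\geq1$, this remainder and its derivatives are $O(y_0^{-1}e^{-c|(a,b)|})$ in the frame $\db\log y_j$.
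\end{enumerate}
\end{lem}

\begin{proof}
(a) Expand along $\mathsf Z$. The trivial character does not occur, since $\Omega(\Q)$ has no point with $d=0$ and $\nu\neq0$. Any other character is trivial on a unique line, which is conjugate to $e_1\otimes w_0$. So (M1) gives the stated sum, provided that the real factor is $\eta$.

By equivariance it suffices to compute this factor at $y_0=y_j=1$. There $A+iB=m\prod_j(1+ib_j)$, and at $a=0$ we have $\phi_m=K$ and $\partial_a\phi_m=2\pi im\Nm(b)K$. Apply Equation~\ref{eq:D} and use $BK_A=AK_B$. The values of $2\pi\kappa_0$ and $2\pi\kappa_1$ are
\begin{gather*}
 \tfrac m2(\Tr b+\Nm b)(2\pi K-K_A)+mK_B,\\
 \tfrac m2(\Tr b-2b_1-\Nm b)(2\pi K-K_A)-mb_2b_3K_B.
\end{gather*}
These are the values of $2\pi e^{-2\pi A}\eta_{m,b}$ on $y_0\partial_{y_0}$ and $y_1\partial_{y_1}$.

(b) By (M2), we must apply the four operators to
\[
 y_0^{1/2}e^{2\pi my_0}\phi_{my_0}(a/\sqrt{y_0},b/\sqrt{y_0}).
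\]
The function $\sqrt xe^xK_0(x)$ is smooth in $1/x$ at $0$, and here its argument is at least $2\pi m(y_0^2+y_0|(a,b)|^2)^{1/2}$. So the displayed function equals $\phi^0/(2\sqrt m)$ up to a remainder of the stated size. The operator $D_{Z_0}$ kills $\phi^0$, and the other three give the summand of Equation~\ref{eq:Theta}.
\end{proof}

\subsection{Lifting forms with poles}
Let $\Gamma\subset\SL_2(\Z)$ be a level fixing $v$. A \emph{principal part} $P$ assigns to each cusp $\gamma^{-1}\infty$ of $\Gamma$, with $\gamma\in\SL_2(\Z)$, a finite sum $\sum P_\gamma(m)q^{-m}$. We require every $m$ to be positive and an $\ell$-unit. Let $h_\gamma$ be the width of the cusp, and put
\[
 \Theta(P)=-\sum_{\gamma,m}h_\gamma P_\gamma(m)\,\Theta_{\varphi_{\gamma v,m}}.
\]
By (M3) and Lemma~\ref{lem:local}, the $\varphi_{\gamma v,m}$ are test functions. So Theorem~\ref{thm:theta} shows that $\Theta(P)$ is integral whenever $P$ has coefficients in $\Lambda$.

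\begin{prop}\label{prop:lift}
Let $G$ be smooth of weight $1$ for $\Gamma$, and suppose that $G-P$ decreases rapidly at each cusp. Then
\[
 \Psi(G)=\lim_{T\to\infty}\int_{(\Gamma\backslash\cH)_{\leq T}}G\,\cK_v\wedge dz_0
\]
is automorphic, and $\db\Psi(G)=\Theta(P)\pm\int\db G\wedge\cK_v\wedge dz_0$. If $G$ is weakly holomorphic with coefficients in $\Lambda$, then $\Psi(G)$ is integral.
\end{prop}

\begin{proof}
Let $G^\flat$ be obtained from $G$ by subtracting $P$ above height $1$ at each cusp. It decreases rapidly, so its integral against $\cK_v$ converges. The subtracted tails pick out the coefficients in Lemma~\ref{lem:kernel}(b), so their integrals converge too. The formula for $\db\Psi(G)$ is Stokes' theorem.

For the last assertion, it is enough to show that $\hol\Psi(G)$ has coefficients in $\Lambda$. Fix $\nu\neq0$, let $y=ty^0$, and unfold the integral of $G^\flat$ by Lemma~\ref{lem:kernel}(a). We obtain a finite sum of integrals of $\eta_{m,b}$ over $0<y_0<\infty$, taken against Fourier coefficients of $G^\flat$.

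On $y_0\leq1$ we have $A=O(t)$ and $|B|\gg t^{3/2}y_0^{-1/2}$, so this range contributes $o(1)$. In the tails, the terms with $a\neq0$ are negligible. The terms with $a=0$ restore the Fourier coefficients of $G$ on $y_0>1$. Hence the $\nu$-th coefficient of $\hol\Psi(G)$ is
\begin{equation}\label{eq:coef}
 -\sum_\gamma\sum_{-mb^\#=\nu}h_\gamma\,c_{\gamma v}(\xi(m,b))\,a_{G|\gamma^{-1}}(-m)\,
 \lim_{t\to\infty}\int_{y_0=0}^\infty\eta_{m,b}.
\end{equation}
The integral counts the signed crossings of the positive $A$-axis, plus a contribution from each end of the path. At $y_0=0$, and at $y_0=\infty$ when $m<0$, we have $r-A\to\infty$ and there is no contribution. At $y_0=\infty$ with $m>0$, the contribution is $\cE(\lambda_{0,b})$ modulo $\frac12\Z$. So the limit lies in $\frac12\Z$, and Equation~\ref{eq:coef} lies in $\Lambda$.
\end{proof}

\subsection{Lifting eigenforms}
For a cusp form $G$, define
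\[
 I(\nu)=\int_{\mathsf N(\A_f)\backslash\SL_2(\A_f)}w_v(g,\nu)\,a_{gG}(\Nm\nu)\,dg,
\]
where $\mathsf N(\widehat\Z)$ and the closure of $\Gamma$ have volume $1$. If $G$ is a translate of $f$, this is a product of local integrals $I_q(\nu)$ of Whittaker functions. The product makes sense for $\nu$ of any signature. Let $\pi_F$ be the base change of $f$, with Hecke eigenvalues $a_F(\mathfrak a)$.

\begin{prop}\label{prop:eigen}
Let $G=f(nz)$ for some $n\geq1$.
\begin{enumerate}[(a)]
\item We have $\Psi(G)=\sum_{\nu\gg0}I(\nu)q^\nu$.
\item Put $\omega_G=G(-\bar z)\,\db\log y$. Then
\[
 \int\omega_G\wedge\cK_v\wedge dz_0
 =\pm\sum_{j=1}^3\sum_\nu I(\nu)\,e^{-4\pi|\nu_j|y_j}q^\nu\,\db\log y_j,
\]
where $\nu$ is negative exactly at the $j$-th place.
\item At a prime $q\nmid6$ where all the data are unramified, $I_q(\nu)$ is $a_F$ of the $q$-part of $(\nu)$.
\end{enumerate}
\end{prop}

\begin{proof}
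(a) The lift is holomorphic, so only $\nu\gg0$ occurs. For such $\nu$ and $d=1$, the path of Equation~\ref{eq:AB} crosses $B=0$ once, downwards and with $A>0$. So $\int\eta_{m,b}=-1$, and Equation~\ref{eq:coef} is $I(\nu)$.

(b) The form $\omega_G$ has the same finite Whittaker functions as $G$. Unfolding therefore gives $I(\nu)q^\nu$ times a closed real $1$-form $\sum_j\gamma_j(y)\,d\log y_j$, for $\Nm\nu<0$. The differences of the four Casimir operators lie in the Joseph ideal, so they kill $\Pi_\infty$. Hence each $\gamma_j$ is a constant times a product of Whittaker functions of eigenvalue $\frac14$ and moderate growth.

Suppose that $\nu$ has signs $(-,+,+)$. Then $\gamma_1=c_1e^{-4\pi|\nu_1|y_1}$. The functions $\gamma_2$ and $\gamma_3$ contain the nonconstant factor $\Gamma(0,4\pi|\nu_1|y_1)$, so closedness makes them vanish. Let $y_1\to0$ with $s=y_0/y_1$ fixed. Then $A\to\nu_2y_2+\nu_3y_3>0$, and $B$ tends to a function of $s$ that decreases from $\infty$ to $-\infty$. So $c_1$ is $\pm$ the integral of $\eta$ along this line, which is $\pm1$. If $\nu\ll0$, the line has $A<0$, and the same limit shows that every $\gamma_j$ vanishes.

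(c) Let $n_1,n_2,n_3\geq0$ be the valuations of the conjugates of $\nu$, and put $n=\sum n_i$. By (M2) and (M3),
\begin{gather*}
 I_q(\nu)=\sum_{j:\,k_j\geq0}(\chi\chi_F)(q)^j\,c(q^{k_j})\,a_{q^{n-2j}},\\
 k_j=\min_{i}\,(j,\ n_i,\ n-n_i-j,\ n-2j).
\end{gather*}
On the other hand, $a_F$ is the trace on $\bigotimes_i\Sym^{n_i}\rho$ of Frobenius composed with its permutation $\sigma\in S_3$. The multiplicity space of $\Sym^{n-2j}\rho\otimes\det^j$ consists of the invariants of four binary vectors of degrees $(n-2j,n_1,n_2,n_3)$. Each such invariant is a fixed monomial in the Pl\"ucker coordinates times a form of degree $k_j$ in $p_{01}p_{23},p_{02}p_{31},p_{03}p_{12}$. These three products span the two-dimensional representation of $S_3$. A transposition has trace $0$ unless $k_j$ is even, and then it acts on the monomial by $(-1)^j$. So the trace of $\sigma$ is $\sgn(\sigma)^jc(q^{k_j})$, as required.
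\end{proof}

\section{Harris--Venkatesh periods at special primes}\label{sec:split}

From now on, $f$ is as in Theorem~\ref{thm:main} and $F$ is its cubic resolvent. The hypothesis is stable under $f\mapsto f^*$, and it is convenient to prove the theorem for $f^*$. Under $\Ad(\rho^\vee)\cong\Ad(\rho)$, the period and regulators of $f^*$ become
\[
 \mathcal P_p=\mathfrak S_p\big(\Tr f(pz)f^*(z)\big),\qquad
 R_p=\chi(p)^{-1}\Reg_{\F_p^\times},\qquad R_\infty=-\Reg_\R.
\]
For $p\equiv1\pmod{\ell^r}$, let $\lg:\F_p^\times\to\Z/\ell^r$ be a surjection. We also regard it as a class in $H^1(X_p,\Z/\ell^r)$. Then
\[
 \lg\mathcal P_p=\pm\langle\lg\cup f(pz),f^*\rangle
\]
under Serre duality on $X_p$. The symbol $\doteq$ denotes congruence modulo $\ell^r$ after multiplication by a nonzero integer that does not depend on $p$, $\ell$ or $r$. This integer also clears denominators.

Call a polynomial in the Hecke operators prime to $N$ a \emph{projector} if it acts on $M_1(\Gamma_1(N))$ as a nonzero integer times the projection to $f$, or to $f^*$. By strong multiplicity one, projectors can be chosen to avoid any finite set of primes.

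\subsection{The quadratic extension}
The group $G_F$ stabilizes a line in $\Ad(\rho)$ and acts on it through a quadratic extension $L/F$. We have $\rho|_{G_F}=\Ind_L^F\mu$, and this representation is irreducible. The line is spanned by the matrix $\iota$ that is $1$ on $\mu$ and $-1$ on its conjugate.

Since $F$ is totally real, the complex conjugations are the three involutions of the normal Klein group. Exactly one of them, $\sigma$, fixes $\iota$. So exactly one real place of $F$ splits in $L$, and we label it first. The character $\mu$ is odd at exactly one of the two places above it. We use that place to regard $L$ as a subfield of $\R$.

Choose $\nu_0\in\cO_F$ with signs $(-,+,+)$, and put $n_0=|\Nm\nu_0|$. Let $M$ be divisible by $6Nn_0$ and by the primes used in one projector to $f^*$. Take $M$ so divisible that the conductors of $\mu$ and $L/F$ divide it. Put $\Sigma=\nu_0(1+M\cO_F\otimes\Z_M)$, where $\Z_M=\prod_{q\mid M}\Z_q$. For $\nu\in F\cap\Sigma$, let $a(\nu)$ be $a_F$ of the prime-to-$M$ part of $(\nu)$. The form
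\[
 \omega^*=\sum_{\nu\in\Sigma,\ \text{signs }(-,+,+)}a(\nu)\,e^{-4\pi|\nu_1|y_1}q^\nu\,\db\log y_1
\]
comes from a vector in the cuspidal representation $\pi_F$. It is harmonic, and it is nonzero since $a(\nu_0)=1$.

The units of $L$ of relative norm $1$ that are $\equiv1\pmod M$ form an infinite cyclic group. They are positive, since $\mu$ is odd. Let $u>1$ be a generator, and let $\bu\in\cU\otimes\Q$ be defined by $\bu(\iota)=u$. Then $R_\infty(\bu)=2\log u$. If necessary we enlarge $\cO$ so that $\iota$ is defined over it; this is undone in Section~\ref{sec:proof}.

A prime $p\nmid M$ is \emph{special} if its Frobenius class in $\Gal(E/\Q)$ contains $\sigma$. Then $a_p=0$ and $p=\fp_1\fp_2\fp_3$ in $F$. The primes $\fp_2$ and $\fp_3$ are inert in $L$, while $\fp_1=\fP_\alpha\fP_{-\alpha}$ with $\mu(\fP_\beta)=\beta$ and $\alpha^2=-\chi(p)$. Thus
\begin{equation}\label{eq:reg}
 \lg R_p(\bu)=-2\alpha^{-1}\lg(u\bmod\fP_\alpha).
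\end{equation}

\begin{prop}\label{prop:special}
Fix a $\overline\Q$-linear map $\pr:\C\to\overline\Q$. For $\ell\nmid M$ and special primes $p\equiv1\pmod{\ell^r}$,
\[
 \pr\big(1/\|f\|_\R^2\big)\,\lg\mathcal P_p\ \doteq\ \pm\pr\big(1/R_\infty(\bu)\big)\,\lg R_p(\bu).
\]
\end{prop}

The proof occupies the rest of this section. Below, $\Gamma_F$ is a sufficiently small level dividing a power of $M$, independent of $p$ and $\ell$. Put $n_i=\mathrm{ord}_{\fp_i}\nu$. Let $\lg_i$ be the character of $\Gamma_0(\fp_i)$ given by $\lg$ of the lower right entry.

\subsection{The closed geodesic}
For $\beta=\pm\alpha$, let $a_\beta(\nu)$ be obtained from $a(\nu)$ by replacing its factor at $\fp_1$ with $\beta^{n_1}$, or with $0$ if $n_1<0$. Put $\Phi_\beta=\sum_{\nu\in\Sigma,\,\nu\gg0}a_\beta(\nu)q^\nu$. Define $\omega_\beta$ like $\omega^*$, with $a_\beta$ in place of $a$. Then $\omega_\alpha+\omega_{-\alpha}=2\omega^*$.

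\begin{lem}\label{lem:torus}
There is an integral form $\vartheta_\beta$ of level $\Gamma_F\cap\Gamma_0(\fp_1)$, cohomologous to $\omega_\beta/(2\log u)$, such that
\[
 \lg_1\cup\,\Phi_\beta=\pm\lg(u\bmod\fP_\beta)\,\cl(\vartheta_\beta).
\]
\end{lem}

\begin{proof}
Consider the pairs $(\mathfrak A,\nu)$, where $\nu\in F\cap\Sigma$ is positive at the last two places and $\mathfrak A$ is a fractional ideal of $\cO_L[1/M]$ of norm $(\nu)$. The elements $x\equiv1\pmod M$ of $L^\times$ act on these pairs, with finitely many orbits and with stabilizer $u^\Z$. Choose representatives $(\mathfrak B,b)$ prime to $\ell p$.

For each representative, give $L$ the form $Q=b\Nm_{L/F}$. Let $\varphi$ be $\mu(\mathfrak B)$ times the indicator of the $x\in\mathfrak B^{-1}$ that are $\equiv1\pmod M$ and prime to $\fP_{-\beta}$. We sum over the representatives without showing this in the notation. Since $\mu((x))=\sgn x$, we have
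\[
 a_\beta(\nu)=\sum_{x\bmod u^\Z,\ Q(x)=\nu}\varphi(x)\sgn x.
\]
At the first place write $Q=xx'$, and define $c_s$ by $\lambda_x^{c_s}=\sqrt{y_1}(xe^{-s}-x'e^s)$. Put $Z(\varphi)=Z_{\varphi,c_0,c_{\log u}}$ and $\vartheta_\beta=\vartheta_{\varphi,c_0}$. The latter is integral by Proposition~\ref{prop:unary}.

As $\varphi$ is $u$-invariant, $Z(\varphi)$ telescopes to $\Phi_\beta$. Also, $\vartheta_\beta$ is cohomologous to the mean of $\vartheta_{\varphi,c_s}$ over $0\leq s\leq\log u$. The integral $\int_\R\lambda e^{-\pi\lambda^2}ds$ is $0$ for $xx'>0$, and it is $\sgn(x)e^{-4\pi|xx'|y_1}$ for $xx'<0$. So this mean is $\omega_\beta/(2\log u)$.

Let $\varphi'(x)$ be $\varphi(x)$ times an integer lift of $\lg(x\bmod\fP_{-\beta})$. In the Weil representation, $\Gamma_0(\fp_1)$ acts on $\varphi'$ by scaling $x\bmod\fP_{-\beta}$ by a diagonal entry. So, up to $\ell^r$ times series of the same kind,
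\[
 Z(\varphi')|\delta-Z(\varphi')=\pm\lg_1(\delta)\Phi_\beta,\qquad
 \db Z(\varphi')=\pm\lg(u\bmod\fP_{-\beta})\,\vartheta_\beta.
\]
Apply Lemma~\ref{lem:cup}, and note that $u$ has norm $1$.
\end{proof}

\subsection{Test vectors}
Let $\Gamma_M$ be a deep principal level dividing a power of $M$ and fixing $f(n_0z)$. Let $K_M$ be its closure in $\SL_2(\Z_M)$. By Lemma~\ref{lem:local} we can define $v$ as follows.
\begin{itemize}
\item At $M$, the function $w_v$ is $1$ on $K_M\times\Sigma$ and vanishes off $\mathsf NK_M\times\Sigma$.
\item At $p$, it is $1$ on $K_1(p)\times\cO_{F,p}$ and vanishes off $\mathsf NK_1(p)\times\cO_{F,p}$. Here $K_1(p)$ is the closure of $\Gamma_1(p)$.
\item Elsewhere, $v$ is spherical.
\end{itemize}
We lift forms and principal parts on $X_1(Np)$ by first substituting $n_0z$ for $z$, and then using $\Gamma=\Gamma_M\cap\Gamma_1(p)$. We keep the notation $\Psi$ and $\Theta$.

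By the injectivity in Lemma~\ref{lem:local}, $v_p$ is fixed by $\mathsf N_F(\cO_{F,p})$. For the same reason it is fixed by the pairs $(\diag(\Nm t,\Nm t^{-1}),\diag(t,t^{-1}))$ with $t\in\cO_{F,p}^\times$. So for $n$ large and $\delta\in\Gamma_F\cap\Gamma_0(p^n)$ with lower right entry $d$,
\begin{equation}\label{eq:equiv}
 \Psi(G)|\delta=\Psi(\langle\Nm d\rangle G),\qquad \Theta(P)|\delta=\Theta(\langle\Nm d\rangle P).
\end{equation}

For the inputs $f(z)$ and $f(pz)$, the factor of $I(\nu)$ at $M$ is $C\cdot1_\Sigma(\nu)$, where $C$ is the level of $\Gamma_M$. The factor at $p$ vanishes unless all $n_i\geq0$. It then equals the coefficient of the input at $p^{n_1+n_2+n_3}$. Recall that $a_{p^j}$ is $\alpha^j$ for even $j$ and $0$ for odd $j$.

\subsection{Proof of Proposition~\ref{prop:special}}
Let $D$ be the cuspidal divisor of $X_p$. Principal parts over $\Lambda$ surject onto $H^1(X_p,\omega(-D))$. Indeed, by duality a failure would give a nonzero form of weight $1$ in characteristic $\ell$ that is killed by $q\,d/dq$. This is impossible \cite{katz}.

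\emph{Transport of the Shimura class.} Let $P$ represent $\lg\cup f(pz)$ modulo $\ell^r$, with the appropriate sign. On the open curve of level $Np$, there is a form modulo $\ell^r$ with principal part $P$ on which $\langle d\rangle-1$ takes the value $\lg(d)f(pz)$. Lift it to a weakly holomorphic form $G$ over $\Lambda$. By the surjectivity above, applied at level $Np$, we may assume that its principal part is $P+\ell^rP'$, with $P'$ of the permitted shape. Proposition~\ref{prop:lift}, Equation~\ref{eq:equiv} and Lemma~\ref{lem:cup} give
\begin{equation}\label{eq:key}
 \cl\Theta(P)=\pm(\lg_1+\lg_2+\lg_3)\cup\Phi,\qquad \Phi=\Psi(f(pz)),
\end{equation}
modulo $\ell^r$ at level $\Gamma_F\cap\Gamma_0(p^n)$. The index of this level in $\Gamma_F$ is prime to $\ell$. Let $\mathrm{Av}$ be the trace to $\Gamma_F$ divided by the index.

\emph{The right side.} By Proposition~\ref{prop:eigen}, $\Phi$ is supported on the $\nu\in\Sigma$ with $n_1+n_2+n_3$ odd. Its coefficient vanishes unless the prime-to-$Mp$ part of $(\nu)$ is a norm from $L$. The character of $L/F$ is trivial on $(\nu/\nu_0)$, so $n_2+n_3$ must be even. Thus
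\[
 \Phi=\frac{C}{2\alpha}(\Phi_\alpha-\Phi_{-\alpha})+\Phi',
\]
where $\Phi'$ is supported on the $\nu$ with all $n_i$ odd.

Both summands come from vectors in $\pi_F$. A local component supported on odd $n_i$ is a multiple of the translate of the spherical vector by $\diag(p^{-1},1)$. Its trace at $\fp_i$ is zero, since $a_p=0$. Taking the trace first at $\fp_1$ therefore removes $\lg_2$ and $\lg_3$ from Equation~\ref{eq:key}. Taking it first at $\fp_2$ removes $\lg_1\cup\,\Phi'$. Lemma~\ref{lem:torus} now gives
\begin{equation}\label{eq:av}
 \mathrm{Av}\cl\Theta(P)\equiv\pm\frac C{2\alpha}\lg(u\bmod\fP_\alpha)\,\mathrm{Av}\cl(\vartheta_\alpha+\vartheta_{-\alpha})\pmod{\ell^r}.
\end{equation}

\emph{A functional.} The boundary of the minimal compactification of $S_{\Gamma_F}$ has codimension $3$. By \cite{lan}, $H^1(S_{\Gamma_F},\omega)$ is therefore the cohomology of the canonical extension. So it comes from a finitely generated $\overline\Z[1/M]$-module, and over $\C$ it is computed by automorphic differential forms \cite{harris}. It follows that
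\[
 \lambda(\zeta)=\pr\big(\langle\zeta,\omega^*\rangle/\langle\omega^*,\omega^*\rangle\big)
\]
is well defined on classes $\zeta$. It factors through $\mathrm{Av}$, and its denominators on integral classes divide a fixed integer. After scaling $\pr$, we may assume that this integer is $1$. Equation~\ref{eq:av} gives
\begin{equation}\label{eq:right}
 \lambda(\Theta(P))\equiv\pm\frac C{2\alpha}\lg(u\bmod\fP_\alpha)\,\pr(1/\log u).
\end{equation}

\emph{The left side.} By Proposition~\ref{prop:lift}, $\lambda\circ\Theta$ factors through $H^1(X_p,\omega(-D))$. So it is the Serre pairing with an integral form $h$ of weight $1$ on $X_p$. All such forms are old at $p$, because an Artin representation of conductor exponent $1$ has ramified determinant. Let $h_1f^*(z)+h_2f^*(pz)$ be the $f^*$-component of $h$.

Cup product with $\lg$ commutes with our projector. Moreover, $\langle\lg\cup f(pz),f^*(pz)\rangle=0$, because the trace of this product to $X_0(p)$ comes from level $1$. Hence
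\begin{equation}\label{eq:left}
 \lambda(\Theta(P))\doteq\pm h_1\lg\mathcal P_p.
\end{equation}

To find $h_1$, evaluate $\lambda\circ\Theta$ on the class of $\omega_f/\|f\|^2_\R$. This class is algebraic, since it is a Hecke eigenclass whose pairing with $f^*$ on $X_1(N)$ is $\pm1$. On $X_p$, it pairs to $\pm(p+1)$ with $f^*(z)$ and to $0$ with $f^*(pz)$.

Its lift is given by Propositions~\ref{prop:lift} and~\ref{prop:eigen}(b). When all $n_i$ are even, $I(\nu)=C\,1_\Sigma(\nu)a(\nu)$. So the $d\bar z_1$-component of the lift of $\omega_f$ differs from $\pm C\omega^*$ by a form supported on the $\nu$ with some $n_i$ odd. This difference is orthogonal to $\omega^*$. Indeed, its cuspidal projection is killed by the self-adjoint $\mathsf N_F(F_p)$-projections onto even triples $(n_i)$, and $\omega^*$ is the $L^2$ sum of its images under these projections. Therefore
\[
 (p+1)h_1=\pm C\pr(1/\|f\|^2_\R).
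\]
Since $p+1\equiv2$, Equations~\ref{eq:reg}, \ref{eq:right} and~\ref{eq:left} prove the proposition. \qed

\section{Comparison of two primes}\label{sec:rec}

We pass from special primes to all primes by Galois deformation theory, following the principle of \cite[Section~4]{hv} and \cite{venkatesh}.

\begin{prop}\label{prop:rec}
Let $\ell\nmid6N$, and let $p,p'\nmid N$ be distinct primes that are $\equiv1\pmod{\ell^r}$. Then
\[
 \lg\mathcal P_p\cdot\lg R_{p'}(\bu)\ \doteq\ \lg\mathcal P_{p'}\cdot\lg R_p(\bu),
\]
with an implied integer that is also independent of $p'$.
\end{prop}

\begin{proof}
Put $k=\cO/\ell^r$.

\emph{A deformation at $p$.} Let $I\supset I_1$ be the Iwahori subgroup of $\GL_2(\Q_p)$ and its pro-$p$ radical. Let $\cV$ be the module of sections of $\omega(-D)$ on the ordinary locus over $k$, of level $K_1(N)I_1$ and with the central character of $f$. For $t=\diag(a,d)\in I$, put $\lg t=\lg(a/d)$. The ordinary locus is affine and all stabilizers have order prime to $\ell$. So there is $G_1\in\cV$ with $(t-1)G_1=\lg(t)f$.

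Let $\cV_1$ consist of the $G\in\cV$ for which every $(t-1)G$ is $I$-invariant. The operator $\mathsf n=\sum_{a\in\F_p^\times}\diag(a,a^{-1})$ kills $\cV_1$, and $p=1$ in $k$. So on $\cV_1$ the quadratic relation for the Hecke operator $s$ of the Weyl element is $s^2=1$. The operator $U=U_p$ is the product of $s$ and the Atkin--Lehner operator, whose square is $\chi(p)$. Thus $U':=sUs=\chi(p)U^{-1}$. We also have $sf=f$ and $(U+U')f=a_pf$.

Replacing $G_1$ by $\frac12(1-s)G_1$, we may assume that $sG_1=-G_1$. Then
\[
 G_p=(U'-U)G_1
\]
is $s$-invariant. Its polar part along the supersingular locus is $I$-invariant, and so is $(T_q-a_q)G_p$ for $q\nmid N\ell p$. Both therefore have level $N$. In particular, the polar part defines a Hecke eigenclass $\zeta_p\in H^1(X_1(N)_k,\omega(-D))$. Its pullback to $X_p$ is $\pm2\lg\cup(U'-U)f$. As $(U'-U)f=2\chi(p)f(pz)-a_pf$, we obtain
\begin{equation}\label{eq:zeta}
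 \langle\zeta_p,f^*\rangle=\pm2\chi(p)\lg\mathcal P_p.
\end{equation}

\emph{Its ramification.} Let $T(g)$, for $g\in G_\Q$, be the trace in the Hecke algebra. Let $\tau$ be an element of inertia at $p$, and let $\phi$ be a Frobenius corresponding to $p$. Local class field theory attaches to $\tau$ an operator $t=\diag(a,1)$, normalized so that the local character with value $U$ at $\phi$ has value $t$ at $\tau$. We claim that on $\cV_1$
\begin{equation}\label{eq:lgc}
 \big(T(g\tau)-tT(g)\big)(U'-U)=(t^{-1}-t)\big(T(g\phi)-UT(g)\big).
\end{equation}
To check this, multiply by a power of the Hasse invariant and lift to characteristic $0$. There we interpret $U'$ as $\det(\phi)U^{-1}$ and use local-global compatibility \cite{carayol}. The identity is exact on a principal series, whose local Galois representation is a sum of two characters. On a twist of the Steinberg representation we have $t=t^{-1}$, and $U'-U$ is a unit times $(p-1)U=\mathsf nU$. The operator $\mathsf n(T(g\tau)-tT(g))$ vanishes on principal series. So the two sides differ by an integral multiple of $\mathsf n$, which proves the claim.

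Apply Equation~\ref{eq:lgc} to $G_1$, and use $(t-1)G_p=\lg(t)(U'-U)f$. This gives
\begin{equation}\label{eq:inertia}
 \big(T(g\tau)-T(g)\big)G_p=-\lg(t)\Tr\big(\rho(g)x_w\big)f,
\end{equation}
where $w\mid p$ is the chosen place.

\emph{A global deformation.} Put $b=\chi(p)^{-1}\lg\mathcal P_{p'}$ and $b'=-\chi(p')^{-1}\lg\mathcal P_p$. By Equation~\ref{eq:zeta}, the eigenclass $b\zeta_p+b'\zeta_{p'}$ pairs to zero with $f^*$. Fix in advance four projectors for each of $f$ and $f^*$, using disjoint sets of primes, so that one of each avoids $\ell,p,p'$. The torsion in $H^1(X_1(N)_{\cO[1/N]},\omega(-D))$ is finite. Hence a fixed integer $n_1$ kills the eigenclass.

So there is a section $G_0$ of level $N$ on the ordinary locus such that $G=n_1(bG_p+b'G_{p'})-G_0$ has no poles. Each $(T_q-a_q)G$ is a cusp form of level $N$ over $k$. Apply to $G$ a fixed multiple of a projector to $f$. We may then assume that all these forms lie in $kf$.

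The formula $(T(g)-\Tr\rho(g))G=\partial(g)f$ now defines a derivation of the weight $1$ Hecke algebra. The determinant over this algebra is unramified at $\ell$, by Calegari--Specter \cite[Theorem~1.1]{cs}. Passing from $\Gamma_1(p)$ to $I_1$ only introduces a twist that is unramified at $\ell$. Since $\ell\geq5$, the reductions of $\rho$ are absolutely irreducible. So $\partial$ comes from a cocycle $c:G_\Q\to M_2(k)$ that is unramified outside $Npp'$. By Equation~\ref{eq:inertia}, there is a fixed integer $n_2\neq0$ with
\[
 c(\tau)=-n_2\,b\lg(t)\,x_w\qquad(w\mid p),
\]
and the same formula holds at $p'$ with $b'$.

\emph{Reciprocity.} The trace-free part of $c$ restricts to a homomorphism $G_E\to\Ad(\rho)\otimes k$. Pair it with a fixed multiple of $\bu$ whose values are $\equiv1$ at all places above $N$, and sum the local reciprocity maps. Only the places above $p$ and $p'$ contribute. Each $w\mid p$ contributes its residue degree times a fixed multiple of $b\lg\Reg_{\F_p^\times}(\bu)$. The sum vanishes, so
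\[
 b\lg\Reg_{\F_p^\times}(\bu)+b'\lg\Reg_{\F_{p'}^\times}(\bu)\doteq0.
\]
This is the assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Write $u=u_1^j$, where $u_1$ generates the units of relative norm $1$ modulo torsion. Let $\ell\nmid M$ and $r\geq1$. The unit $u_1$ is not an $\ell$-th power in $L$. Since $\mu_\ell\not\subset L$, it is not one in the abelian extension $L(\mu_{\ell^r})$ either. Furthermore, $E\cap\Q(\mu_{\ell^r})=\Q$, and $[E:L]$ is a power of $2$. By Chebotarev's theorem, there are infinitely many special primes $p'\equiv1\pmod{\ell^r}$ such that $u_1$ is not an $\ell$-th power modulo $\fP_\alpha$. For these primes, Equation~\ref{eq:reg} shows that $\lg R_{p'}(\bu)$ is $j$ times a unit.

Put $c_f=\|f\|^2_\R/R_\infty(\bu)$. Suppose that $c_f$ were transcendental. We could then choose $\pr$ to vanish at $1/\|f\|_\R^2$ but not at $1/R_\infty(\bu)$. Proposition~\ref{prop:special} would fail at $p'$ for large $r$. So $c_f$ is algebraic, and that proposition becomes
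\[
 \lg\mathcal P_{p'}\doteq\varepsilon\,c_f\lg R_{p'}(\bu),
\]
with an absolute sign $\varepsilon$.

Let $p\nmid6N$ be any prime with $p\equiv1\pmod{\ell^r}$. Choose $p'\neq p$ as above, substitute into Proposition~\ref{prop:rec}, and cancel $\lg R_{p'}(\bu)$ at the cost of the factor $j$. We obtain
\begin{equation}\label{eq:final}
 \lg\mathcal P_p\doteq\varepsilon\lg R_p(c_f\bu).
\end{equation}

The element $c_f\bu$ is characterized by $R_\infty(c_f\bu)=\|f\|_\R^2$, so it does not depend on $\nu_0$ or $M$. We can make two choices of $M$ whose common prime factors all divide $6N$. Hence Equation~\ref{eq:final} holds for every $\ell\nmid6N$, with one implied integer.

The periods $\mathcal P_p$ have coefficients in the original ring $\cO$. Apply an automorphism of $\overline\Q$ fixing that ring to Equation~\ref{eq:final} at the primes $p'$, and let $r\to\infty$. This shows that the automorphism fixes $c_f\bu$. So $\bu_{f^*}:=c_f\bu$ lies in $\cU\otimes\Q$, formed with the original coefficients.

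Finally, the maps $\lg$ with $\ell^r\,\|\,p-1$ and $\ell\nmid6N$ detect every element of $\F_p^\times\otimes\cO[1/6N]$. Equation~\ref{eq:final} therefore gives (b) for $f^*$. Part (a) holds by construction, since $\|f^*\|_\R=\|f\|_\R$. Uniqueness holds because $\cU$ has rank $1$ and $R_\infty\neq0$. Exchanging $f$ and $f^*$ proves Theorem~\ref{thm:main}. \qed

\end{document}
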